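\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\Op{\mathrm{Op}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{property}{Property}
\newenvironment{proof}{\paragraph{Proof}}{\hfill$\Box$\bigskip}

\begin{document}

\title{Ergodicity in any dimension for geodesic flows with bounded measurable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the geodesic flow of a closed manifold with curvature between two negative constants is a Kolmogorov flow for the Liouville measure, with no continuity assumption on the curvature. The result holds in every dimension, for $C^{1,1}$ metrics and more generally for spaces of bounded curvature in the sense of Alexandrov. It rests on the fact that the differential of the flow belongs to $H^{1/2}$.
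\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq2$, with a Riemannian metric $g$. The equation
\begin{equation}
\dot x=v,\qquad \dot v=-\Gamma(x)(v,v),\qquad |v|_g=1,
\end{equation}
defines the geodesic flow $\phi_t$, which preserves the Liouville probability measure $\mu$. If $g$ is smooth and negatively curved, this flow is ergodic. The geometric hypothesis only concerns the size of the curvature, but the classical proofs also use its modulus of continuity. We show that none is needed. The metrics that we consider are those with the following

\begin{property}\label{P}
There are smooth metrics $g_\nu$ on $M$, bounded in $C^{1,3/4}$ and converging to $g$ in $C^1$, whose sectional curvatures lie in a fixed compact subset of $(-\infty,0)$.
\end{property}

This class contains every $C^{1,1}$ metric whose curvature is almost everywhere below a negative constant. It also contains every compact geodesically complete space of dimension at least $2$ with curvature between two negative constants in the sense of Alexandrov (see Section~\ref{sec:red}). For such metrics the flow is well defined and Lipschitz, but the curvature is only an $L^\infty$ tensor. Our main result is

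\begin{thm}\label{thm}
Assume that $g$ has Property~\ref{P}. Then $(\phi_t,\mu)$ is a Kolmogorov flow, that is, its Pinsker $\sigma$-algebra is trivial. In particular it is ergodic and mixing of all orders.
\end{thm}

Because the class includes the limits of smooth pinched metrics, the theorem also gives information in the smooth case.

\begin{cor}\label{cor}
Given $n$, $B$, $D$ and $\delta>0$, there is $T_0$ with the following property. Let $(M,g)$ be smooth, closed and connected, of dimension $n$, with curvature in $[-B,-1]$, diameter at most $D$ and volume at least $1/D$. Then for every $1$-Lipschitz function $u$ on its unit tangent bundle and every $T\geq T_0$,
\[
\Big\|\frac1T\int_0^Tu\circ\phi_t\,dt-\int u\,d\mu\Big\|_{L^2(\mu)}\leq\delta .
\]
\end{cor}

Ergodicity in variable negative curvature is due to Hopf \cite{Ho} for surfaces and to Anosov \cite{An} in any dimension. We refer to \cite{AS} for the Kolmogorov property and to \cite{OW} for the Bernoulli property. These results depend on the absolute continuity of the stable and unstable foliations. This is proved for $C^3$ metrics in \cite{Br}, and the argument extends to $C^{1+\alpha}$ flows \cite{BP}, hence to $C^{2,\alpha}$ metrics.

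For general hyperbolic systems, some regularity of the differential is needed. The foliations of a $C^1$ Anosov diffeomorphism may fail to be absolutely continuous \cite{RY}, and a $C^1$ expanding map preserving Lebesgue measure may fail to be ergodic \cite{Qu}. Discontinuous differentials are allowed in Sinai's theory \cite{Si,LW}, provided that the discontinuities lie on regular hypersurfaces. No such structure is available here. In another direction, the Bowen--Margulis measure is well understood on CAT$(-1)$ spaces \cite{Ro}, because it has a product structure by construction. For the Liouville measure, this structure is precisely what is in doubt. We are not aware of a published ergodicity theorem for it that only requires bounded curvature.

The proof does not use the invariant foliations. Its first step is to show that $D\phi_t\in H^{1/2}$. The curvature depends only on the position, and it enters $D\phi_t$ only through time integrals. The gain of half a derivative is therefore dual to the averaging lemma of Golse, Lions, Perthame and Sentis \cite{GLPS}. Mean square estimates on the integral of a rough coefficient along trajectories were used by Champagnat and Jabin \cite{CJ} for Newton's equation. We need the exact exponent $1/2$ under a curvature bound alone, and we obtain it from an inequality of Guillemin and Kazhdan \cite{GK} and Paternain, Salo and Uhlmann \cite{PSU}.

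In the second step we decompose functions along frequency cones and dyadic shells, following Baladi and Tsujii \cite{BT}. As in radial point estimates \cite{DZ}, hyperbolicity then forces invariant functions to be regular. The roughness of the flow creates, at scale $\rho$, an error of the form
\[
\big(L^2\mbox{ oscillation of }D\phi_t\big)\times\big(L^2\mbox{ oscillation of }f\big).
\]
The first factor is $o(\rho^{1/2})$. For the indicator function of an invariant set, this leads to a squared oscillation of size $o(\rho)$, which is too small for the set to have a boundary. The threshold $o(\rho)$ plays a similar role in Sinai's local ergodic theorem \cite{Si,LW}. Thus the half derivative given by averaging is exactly what the argument requires.

The method gives no rate of mixing, and we do not prove the Bernoulli property. We also do not know whether the lower bound on the curvature can be removed.

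Section~\ref{sec:prelim} states the two main estimates and deduces Th.~\ref{thm} from them. They are proved in Sections~\ref{sec:flow} and~\ref{sec:osc}.

\paragraph{Notation}
\begin{itemize}
\item $N$ is the manifold of tangent half-lines of $M$, of dimension $m=2n-1$, and $\pi:N\to M$ is the projection. We identify $N$ with the unit tangent bundle of each metric under consideration.
\item $|z-y|$ is the distance of a fixed smooth auxiliary metric on $N$, and $|\zeta|$ is the corresponding norm on covectors.
\item $X$ is the geodesic vector field and $\|\cdot\|_p$ is the norm of $L^p(\mu)$.
\item The scale $\rho$ lies in $(0,1]$. We write $\eps(\rho)$ for any bounded nonnegative function which tends to $0$ with $\rho$. The constants $C$ never depend on $\rho$ or $\nu$.
\end{itemize}

\section{Preliminary results}\label{sec:prelim}

\subsection{Reduction of the problem}\label{sec:red}

We first check Property~\ref{P} in the two cases mentioned above. If $g\in C^{1,1}$, mollify $g$ in charts and glue the results with a partition of unity. The curvature is affine in $\partial^2g$, with coefficients continuous in $(g,\partial g)$. The new curvature tensor is therefore a convex combination of local averages of the old one, up to an error that tends to $0$ uniformly.

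A space of bounded curvature in the sense of Alexandrov is a Lipschitz limit of smooth manifolds with almost the same curvature bounds, by a theorem of Nikolaev \cite{Ni,BN}. One then applies the Cheeger--Gromov compactness theorem \cite{GW,Pe}: a sequence with bounded curvature and diameter, and volume bounded below, has a subsequence which converges in $C^{1,3/4}$ after pulling back by diffeomorphisms.

By scaling, we assume from now on that the curvature of $g_\nu$ lies in $[-B,-1]$. At $z=(x,v)$, the space $T_zN$ is the sum of $\RR X$, a horizontal copy of $v^\perp$ and a vertical copy of $v^\perp$. We write the corresponding components of $\zeta\in T_z^*N$ as $(\tau,\xi,\eta)$, where $\tau=\zeta(X)$, and put
\[
|\zeta^\perp|^2=|\xi|_g^2+|\eta|_g^2,\qquad q(\zeta)=-\langle\xi,\eta\rangle_g .
\]
This splitting and the field $X$ only involve the metric and its first derivatives. They are bounded in $C^{3/4}$ and converge uniformly as $\nu\to\infty$. The density of $\mu$ only involves the metric, and is positive and $C^1$.

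For a smooth metric, the Jacobi equation shows that the covector $\zeta_t=D\phi_t(z)^{-T}\zeta$ satisfies, in a parallel frame,
\begin{equation}\label{jacobi}
\dot\tau=0,\qquad\dot\xi=R(\eta,v)v,\qquad\dot\eta=-\xi .
\end{equation}
Hence the flows $\phi^\nu_t$ of $g_\nu$ are uniformly Lipschitz on bounded time intervals. Any limit is a Lipschitz flow which preserves $\mu$, is tangent to $X$, and has geodesics as orbits. Conversely, the universal cover of $(M,g)$ is CAT$(0)$, so each of its segments is the limit of the $g_\nu$-segments with the same endpoints. The limit is therefore unique, and it is the geodesic flow $\phi_t$ of $g$.

Our first estimate is

\begin{prop}\label{prop:flow}
For every $t$, the differentials $D\phi_t^\nu$, written in charts, are bounded in $H^{1/2}$. Consequently $D\phi_t\in H^{1/2}$, and $D\phi^\nu_t\to D\phi_t$ almost everywhere along a subsequence.
\end{prop}

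The second assertion follows from the first by Rellich's theorem. It allows us to pass the hyperbolicity to the limit. Put $\kappa=e^{-2B}/2$ and define the open cones
\[
\mathcal W^\pm=\{\pm q(\zeta)>-\kappa|\zeta^\perp|^2\},\qquad\mbox{so that}\quad\mathcal W^+\cup\mathcal W^-=\{\zeta^\perp\neq0\}.
\]

\begin{lem}\label{lem:cone}
For each $t\geq1$, almost every $z$ and every $\zeta\in\mathcal W^\pm\cap T_z^*N$,
\[
\tau(\zeta_{\pm t})=\tau(\zeta),\qquad\pm q(\zeta_{\pm t})\geq\kappa\,e^{2(t-1)}|\zeta^\perp|^2 .
\]
\end{lem}

\begin{proof}
For $g_\nu$, Eq.~\eqref{jacobi} gives $\dot q\geq|\zeta_t^\perp|^2\geq2|q|$ and $|\zeta^\perp_t|\geq e^{-B|t|}|\zeta^\perp|$. If $\zeta\in\mathcal W^+$, then $q(\zeta_1)\geq\kappa|\zeta^\perp|^2$, and the bound at time $t$ follows by Gronwall's lemma. The other sign is symmetric. We let $\nu\to\infty$ using Prop.~\ref{prop:flow}.
\end{proof}

We measure the oscillation of a function at scale $\rho$ by
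\[
\omega(f,\rho)^2=\iint|f(y)-f(z)|^2\,w_\rho(z,y)\,d\mu(y)\,d\mu(z),\qquad
w_\rho(z,y)=\frac{\rho^{-m}}{(1+|z-y|/\rho)^{m+3}} .
\]
The quotient $w_\rho/\rho$ is at most $|z-y|^{-m-1}$ and tends to $0$ off the diagonal. By dominated convergence,
\begin{equation}\label{little}
f\in H^{1/2}\quad\Longrightarrow\quad\omega(f,\rho)^2=o(\rho).
\end{equation}

Let $\Pi$ be the Pinsker $\sigma$-algebra of $\phi_1$, that is, its largest factor of zero entropy. We use the following classical facts \cite{Rk}, which do not require ergodicity. The algebra $\Pi$ is invariant under all $\phi_t$, and eigenfunctions of the flow are $\Pi$-measurable. It is also the Pinsker algebra of $\phi_L$ for every integer $L\neq0$. Finally, if an increasing sequence of finite partitions $\mathcal A$ generates the Borel sets, then the tails
\begin{equation}\label{tail}
\bigcap_{k\geq0}\ \bigvee_{i\geq k}\phi_{-iL}\mathcal A
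\end{equation}
increase to $\Pi$.

For $\Lambda>0$, let $\mathcal P_\Lambda$ be the set of real $\Pi$-measurable functions such that
\[
|f|\leq1,\qquad\|f\circ\phi_t-f\|_1\leq\Lambda|t|\quad\mbox{for all }t.
\]
This set is invariant under the flow. Our second estimate is

\begin{prop}\label{prop:osc}
Fix $\Lambda>0$.
\begin{itemize}
\item[(i)] There is $C$ such that $\omega(f,\rho)^2\leq C\rho$ for all $f\in\mathcal P_\Lambda$ and all $\rho$.
\item[(ii)] Any indicator function in $\mathcal P_\Lambda$ is almost everywhere equal to a function of $x$ alone.
\end{itemize}
\end{prop}

\subsection{From Prop.~\ref{prop:osc} to Th.~\ref{thm} and Cor.~\ref{cor}}

We first show that $1_E\in\mathcal P_\Lambda$ implies $\mu(E)\in\{0,1\}$. By (ii), each function $1_E\circ\phi_t$ is invariant under the flip $\iota(x,v)=(x,-v)$. Since $\phi_t\circ\iota=\iota\circ\phi_{-t}$, we get $1_E\circ\phi_t=1_E\circ\phi_{-t}$ for all $t$, so $E$ is invariant. Write $1_E=u\circ\pi$. By Fubini's theorem, there is $x$ such that $u(\exp_xh)=u(x)$ for almost every $h\in T_xM$. The map $\exp_x$ is locally Lipschitz and onto, so $u$ is constant almost everywhere.

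In particular, the flow is ergodic. Suppose that $f\neq0$ and $f\circ\phi_t=e^{i\lambda t}f$ with $\lambda\neq0$. The law of $f$ is then invariant under rotations. The set $E=\{\mathrm{Re}\,f>0\}$ therefore satisfies $0<\mu(E)\leq1/2$ and $1_E\in\mathcal P_{|\lambda|}$, which is impossible. So all eigenfunctions are constant.

By (i) and the Riesz--Kolmogorov criterion, the orbit of any $f\in\mathcal P_\Lambda$ is relatively compact in $L^2$. Such a function lies in the closed span of the eigenfunctions, hence is constant. Now let $f$ be any real $\Pi$-measurable function with $|f|\leq1$. The average $s^{-1}\int_0^sf\circ\phi_t\,dt$ belongs to $\mathcal P_{2/s}$ and converges to $f$ in $L^2$ as $s\to0$. Hence $f$ is constant, and Th.~\ref{thm} is proved.

If Cor.~\ref{cor} were false, there would be metrics $g_\nu$, $1$-Lipschitz functions $u_\nu$ of mean zero and times $T_\nu\to\infty$ for which the time averages have norm larger than $\delta$. By compactness, we may assume that $g_\nu$ converges to a metric with Property~\ref{P} and that $u_\nu\to u$ uniformly. Fix $T$ and cut $[0,T_\nu]$ into intervals of length $T$ and a shorter remainder. Letting $\nu\to\infty$ gives $\delta\leq\|T^{-1}\int_0^Tu\circ\phi_t\,dt\|_2$. For large $T$, this contradicts ergodicity.

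\section{Control of $D\phi_t$: Proof of Prop.~\ref{prop:flow}}\label{sec:flow}

In this section the metric is one of the smooth $g_\nu$. We omit the index, and write $\|\cdot\|$ for $L^2$ norms.

\subsection{An averaging lemma under a curvature bound}

A function on $N$ decomposes as $u=\sum_{k\geq0}u_k$, where $u_k$ is a spherical harmonic of degree $k$ on each fiber. In particular $u_0$ is the average of $u$ in $v$. One has $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. We use the following result (\cite{GK} for surfaces, \cite[Section 5]{PSU} in general). On a closed manifold of nonpositive curvature, every smooth $u$ of pure degree $k\geq2$ satisfies
\begin{equation}\label{PSU}
\|X_-u\|\leq D_k\|X_+u\|,
\end{equation}
where $D_k=1$ if $n\neq3$ and $D_k^2=1+(k+1)^{-2}(2k-1)^{-1}$ if $n=3$. We only need that $\prod_kD_k<\infty$.

For $\lambda=2,4,8,\dots$, let $E_\lambda$ be the spectral projector of $\sqrt{-\Delta_g}$ on $[\lambda,2\lambda)$. Let $E_1$ be the projector on $[0,2)$.

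\begin{lem}\label{lem:av}
There is $C$, depending only on $n$ and $B$, such that for every smooth function $u$ on $N$,
\[
\|E_\lambda u_0\|\leq C\lambda^{-1/2}\big(\|u\|+\|Xu\|\big).
\]
\end{lem}

\begin{proof}
We may assume that $\lambda\geq2$. Let $\nabla$ be the full horizontal gradient on $N$, so that $X=v\cdot\nabla$. The operator $\mathcal L=\nabla^*\nabla$ preserves the degree, and in each degree it is the connection Laplacian of a vector bundle over $M$. Put $G=(1+\lambda^{-2}\mathcal L)^{-1}$. Then $\|G\|\leq1$ and $\|\nabla G\|\leq\lambda$.

The Ricci identity gives $\nabla X=X\nabla+\mathcal R$, where $\mathcal Ru$ is a contraction of the curvature tensor with $v$, $v$ and $\nabla_vu$. Since $X$ is skew-symmetric,
\[
[\mathcal L,X]=\mathcal R^*\nabla+\nabla^*\mathcal R,\qquad[X,G]=\lambda^{-2}G\,[\mathcal L,X]\,G .
\]
On functions whose components have degree at most $2\lambda+1$, we have $\|\mathcal R\varphi\|\leq C\|\nabla_v\varphi\|\leq C\lambda\|\varphi\|$. For two such functions,
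\[
|\langle[X,G]\varphi,\varphi'\rangle|\leq\lambda^{-2}\big(\|\nabla G\varphi\|\,\|\mathcal RG\varphi'\|+\|\mathcal RG\varphi\|\,\|\nabla G\varphi'\|\big)\leq C\|\varphi\|\,\|\varphi'\|.
\]
No derivative of the curvature occurs in this estimate.

Put $U_k=Gu_k$ and $r_k=X_+U_{k-1}+X_-U_{k+1}$, which is the component of degree $k$ of $XGu$. For $k\leq2\lambda$, both $r_k$ and $(GXu)_k$ only involve components of $u$ of degree at most $2\lambda+1$. Therefore
\[
\sum_{k=1}^{2\lambda}\|r_k\|^2\leq C\big(\|u\|+\|Xu\|\big)^2 .
\]
By \eqref{PSU}, $\|X_+U_{k-1}\|\leq D_{k+1}\|X_+U_{k+1}\|+\|r_k\|$. Iterating over odd $k$, we find for every $1\leq l\leq\lambda$ that
\[
\|X_+U_0\|\leq C\|X_+U_{2l}\|+C\lambda^{1/2}\big(\|u\|+\|Xu\|\big).
\]
On the other hand $\sum_l\|X_+U_{2l}\|^2\leq\sum_l\|\nabla U_{2l}\|^2\leq\lambda^2\|u\|^2$. So we can choose $l\leq\lambda$ with $\|X_+U_{2l}\|^2\leq\lambda\|u\|^2$. The lemma follows, because $\|\nabla U_0\|^2=n\|X_+U_0\|^2$ and $\|E_\lambda u_0\|\leq5\lambda^{-1}\|\nabla U_0\|$.
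\end{proof}

\subsection{Integrals along geodesics}

For a function $h$ on $M$ and $|t|\leq1$, put $I_th=\int_0^th\circ\pi\circ\phi_s\,ds$. Given a smooth $\varphi$ on $N$, the function $u=\int_0^t\varphi\circ\phi_{-s}\,ds$ satisfies
\[
Xu=\varphi-\varphi\circ\phi_{-t},\qquad\langle I_th,\varphi\rangle=\langle h,u_0\rangle .
\]
Lemma~\ref{lem:av} gives $\|I_th\|\leq C\sum_\lambda\lambda^{-1/2}\|E_\lambda h\|$. Since $\|E_\lambda h\|\leq C\min(\|h\|,\lambda\|h\|_{H^{-1}})$, we obtain
\begin{equation}\label{xray}
\|I_th\|^2\leq C\,\|h\|_{L^2}\|h\|_{H^{-1}} .
\end{equation}
The norms on the right are equivalent for all the $g_\nu$, uniformly in $\nu$.

Let $N'\subset N$ be a small coordinate ball and let $t_0>0$ be small. The geodesics $x(s,z)$ with $z\in N'$ and $|s|\leq t_0$ then stay in a fixed compact subset $M'$ of a chart of $M$.

\begin{lem}\label{lem:xray}
For $|t|\leq t_0$, one has $\|I_th\|_{H^{1/2}(N')}\leq C\|h\|_{L^2(M')}$.
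\end{lem}

\begin{proof}
Extend $h|_{M'}$ by zero to $\RR^n$ and take its Littlewood--Paley decomposition $h=\sum_\lambda h_\lambda$. Apply \eqref{xray} to $h_\lambda$ and $\partial_kh_\lambda$, multiplied by a fixed cutoff equal to $1$ near $M'$. This gives, in $L^2(N')$,
\[
\|I_sh_\lambda\|\leq C\lambda^{-1/2}\|h_\lambda\|,\qquad\|I_s\partial_kh_\lambda\|\leq C\lambda^{1/2}\|h_\lambda\|.
\]
Differentiating in $z$ and integrating by parts in time,
\[
\partial_zI_th_\lambda=(I_t\partial_kh_\lambda)\,\partial_zx^k(t)-\int_0^t(I_s\partial_kh_\lambda)\,\partial_zv^k(s)\,ds .
\]
The factors $\partial_zx$ and $\partial_zv$ are bounded, because the flow is uniformly Lipschitz. Hence $\|I_th_\lambda\|_{H^1(N')}\leq C\lambda^{1/2}\|h_\lambda\|$. We conclude with the interpolation inequality
\[
\Big\|\sum_\lambda\varphi_\lambda\Big\|_{H^{1/2}}^2\leq C\sum_\lambda\big(\lambda\|\varphi_\lambda\|^2+\lambda^{-1}\|\varphi_\lambda\|_{H^1}^2\big).
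\]
\end{proof}

\subsection{Conclusion}

The space $H^{1/2}\cap L^\infty$ is an algebra. It contains $C^{3/4}$ and is stable under bi-Lipschitz changes of variable. By the chain rule, it is enough to bound $D\phi_t$ on $N'$ for $|t|\leq t_0$.

Write the Jacobi equation for the coordinates of a Jacobi field and of its covariant derivative. Its fundamental matrix solves
\[
\partial_tY=Q(t,z)\,Y,\quad Y(0,z)=\mathrm{Id},\qquad Q(t,z)=\sum_ih_i(x(t,z))\,P_i(v(t,z)).
\]
The $P_i$ are fixed polynomial matrices. Each $h_i$ is a constant, a Christoffel symbol or a component of the curvature, so the $h_i$ are uniformly bounded. The matrix $D\phi_t$ is obtained from $Y$ by multiplying on both sides by matrices bounded in $C^{3/4}$. It remains to bound $Y$.

The primitive $\mathcal Q(t,z)=\int_0^tQ(s,z)\,ds$ equals
\[
\sum_i\Big((I_th_i)\,P_i(v(t))-\int_0^t(I_sh_i)\,\partial_s[P_i(v(s))]\,ds\Big).
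\]
Here $P_i(v(s))$ and its time derivative are bounded in $C^{3/4}(N')$. By Lemma~\ref{lem:xray}, $\mathcal Q(t,\cdot)$ is bounded in $H^{1/2}(N')$. Finally,
\[
Y(t,z)^{-1}Y(t,y)-\mathrm{Id}=\int_0^tY(s,z)^{-1}\,\partial_s\big[\mathcal Q(s,y)-\mathcal Q(s,z)\big]\,Y(s,y)\,ds .
\]
The matrices $Y^{\pm1}$ are uniformly Lipschitz in $s$. An integration by parts gives
\[
|Y(t,y)-Y(t,z)|\leq C|\mathcal Q(t,y)-\mathcal Q(t,z)|+C\int_{-t_0}^{t_0}|\mathcal Q(s,y)-\mathcal Q(s,z)|\,ds .
\]
This bounds the Gagliardo seminorm of $Y(t,\cdot)$ and proves Prop.~\ref{prop:flow}.

\section{Control of $\omega(f,\rho)$: Proof of Prop.~\ref{prop:osc}}\label{sec:osc}

We now work with the limit flow.

\subsection{Localization in frequency}

Let $b(z,\zeta)$ be a function on $T^*N$, supported in a compact set disjoint from the zero section. We assume that it is measurable in $z$ and smooth in $\zeta$, with uniform bounds. Put
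\[
\check b(z,h)=(2\pi)^{-m}\int_{T_z^*N}e^{-i\zeta\cdot h}\,b(z,\zeta)\,d\zeta,\qquad\|b\|_*=\sup_z\int_{T_zN}|\check b(z,h)|\,dh .
\]
Here $dh$ is the Lebesgue measure defined by the density of $\mu$ at $z$, and $d\zeta$ is the dual measure. Let $\ell_z$ be the inverse of the exponential map of the auxiliary metric, defined for $|z-y|\leq r_0$. We set
\begin{gather*}
k_b(z,y)=\rho^{-m}\,\check b\big(z,\ell_z(y)/\rho\big)\,1_{|z-y|\leq r_0},\\
\Op_\rho(b)f(z)=\int k_b(z,y)\,\big(f(y)-f(z)\big)\,d\mu(y).
\end{gather*}
We call $b$ a \emph{symbol} if it is moreover smooth on $T^*N$ and even in $\zeta$.

The functions $\check b(z,\cdot)$ are bounded in the Schwartz class. Thus $|k_b|\leq Cw_\rho$, and for every $K$,
\begin{equation}\label{schwartz}
|\check b(z,h)-\check b(z,h')|\leq C_K|h-h'|\,\big(1+\min(|h|,|h'|)\big)^{-K}.
\end{equation}
At a fixed distance from the diagonal, $k_b$ is $O(\rho^K)$ for all $K$, while $w_\rho\geq\rho^3/C$ everywhere. We may therefore compute in charts, up to errors $O(\rho)\,w_\rho$ in the kernels. In a chart, we may also replace $\ell_z(y)$ by $y-z$ and freeze the density of $\mu$ at $z$, with errors of the same size. We do so below without further comment. Since $b(z,0)=0$, one consequence is
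\begin{equation}\label{mean}
\int k_b(z,y)\,d\mu(y)=O(\rho).
\end{equation}

\subsection{Transport by the flow}

The important point in the next lemma is that the leading constant $\|b\|_*$ does not depend on $t$.

\begin{lem}\label{lem:tr}
Fix $t$. Let $b$ and $p$ be symbols such that, for almost every $z$, $p(\phi_tz,\cdot)=1$ on $D\phi_t(z)^{-T}\,\mathrm{supp}\,b(z,\cdot)$. Then there are nonnegative kernels $\mathcal K_\rho$ and $\delta_\rho$ with
\[
\sup_u\int\mathcal K_\rho(z,u)\,d\mu(z)\leq\|b\|_*+C\rho,\qquad\iint\delta_\rho^2\,w_\rho\,d\mu\,d\mu\leq\eps(\rho)\,\rho,
\]
such that for almost every $z$ and all bounded Borel functions $f$,
\begin{equation}\label{point}
\begin{split}
|\Op_\rho(b)(f\circ\phi_t)(\phi_{-t}z)|\leq{}&\int\mathcal K_\rho(z,u)\,|\Op_\rho(p)f(u)|\,d\mu(u)\\
&+\int\delta_\rho(z,y)\,|f(y)-f(z)|\,w_\rho(z,y)\,d\mu(y).
\end{split}
\end{equation}
In particular, with $\eps$ independent of $f$,
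\begin{equation}\label{tr}
\|\Op_\rho(b)(f\circ\phi_t)\|_1\leq\|b\|_*\,\|\Op_\rho(p)f\|_1+\eps(\rho)\,\rho^{1/2}\,\omega(f,\rho).
\end{equation}
\end{lem}

\begin{proof}
Call a kernel \emph{negligible} if its modulus is at most $\delta_\rho w_\rho$ for some $\delta_\rho$ as in the statement. Any kernel of size $O(\rho)\,w_\rho$ is negligible.

Let $\Psi=\phi_{-t}$, $A=D\Psi$ and $\tilde b(z,\zeta)=b(\Psi z,A(z)^{-T}\zeta)$. The assumption says that $\tilde b\,p=\tilde b$. Since $\Psi$ preserves $\mu$, the matrix $A$ has Jacobian $1$ for the measures $dh$. Hence
\[
\check{\tilde b}(z,h)=\check b(\Psi z,A(z)h),\qquad\|\tilde b\|_*\leq\|b\|_* ,
\]
where we set $\tilde b=0$ on the exceptional null set. The invariance of $\mu$ also gives
\begin{equation}\label{cv}
\Op_\rho(b)(f\circ\phi_t)(\Psi z)=\int k_b(\Psi z,\Psi y)\,\big(f(y)-f(z)\big)\,d\mu(y).
\end{equation}

\emph{Step 1: the kernel $k_b(\Psi z,\Psi y)-k_{\tilde b}(z,y)$ is negligible.}
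We use small convex charts which $\Psi$ maps into charts. For almost every $(z,y)$, the vectors $\Psi y-\Psi z$ and $A(z)(y-z)$ both have length comparable to $|y-z|$. Their difference is at most $\delta(z,y)|y-z|$, where
\[
\delta(z,y)=C\int_0^1|A(z+s(y-z))-A(z)|\,ds .
\]
By \eqref{schwartz}, the kernel is bounded by $C(\delta+\rho)\,w_\rho$. The substitution $y'=z+s(y-z)$ gives
\[
\iint\delta^2\,w_\rho\leq C\int_0^1\omega(A,s\rho)^2\,ds,
\]
where $\omega(A,\cdot)$ is computed in the chart. This is $o(\rho)$ by Prop.~\ref{prop:flow} and \eqref{little}.

\emph{Step 2: the kernel $\int k_{\tilde b}(u,z)\,k_p(u,y)\,d\mu(u)-k_{\tilde b}(z,y)$ is negligible.}
In a chart, replace $\tilde b(u,\cdot)$, $p(u,\cdot)$ and the density of $\mu$ at $u$ by their values at $z$. As $\tilde b$ is even, the integral becomes a convolution. It equals $k_{\tilde bp}(z,y)=k_{\tilde b}(z,y)$ up to $O(\rho)\,w_\rho$.

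Each seminorm of $\tilde b(u,\cdot)-\tilde b(z,\cdot)$ is at most $C(|A(u)-A(z)|+|u-z|)$. Moreover $w_\rho(u,y)\leq(1+|u-z|/\rho)^{m+3}\,w_\rho(z,y)$, and the extra factor is absorbed by the rapid decay in $|u-z|/\rho$. The error made in the replacement is thus at most
\[
C\,w_\rho(z,y)\Big(\rho+\int|A(u)-A(z)|\,w_\rho(z,u)\,d\mu(u)\Big).
\]
The $L^2$ norm of the bracket is at most $C(\rho+\omega(A,\rho))=o(\rho^{1/2})$.

\emph{Step 3.} By the first two steps, we may replace the kernel in \eqref{cv} by the composed kernel of Step 2. The resulting expression is
\[
\int k_{\tilde b}(u,z)\,\Op_\rho(p)f(u)\,d\mu(u)+\int k_{\tilde b}(u,z)\,\big(f(u)-f(z)\big)\Big(\int k_p(u,y)\,d\mu(y)\Big)d\mu(u).
\]
By \eqref{mean}, the second term has a negligible kernel. This proves \eqref{point} with $\mathcal K_\rho(z,u)=|k_{\tilde b}(u,z)|$. To get \eqref{tr}, integrate in $z$, apply the Cauchy--Schwarz inequality, and use $\|\Op_\rho(p)f\|_1\leq C\omega(f,\rho)$.
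\end{proof}

The covectors with $\zeta^\perp=0$ are not expanded by the flow. Near them we use the following estimate instead.

\begin{lem}\label{lem:neutral}
If the symbol $b$ is supported in $\{\tau\neq0\}$, then for $f\in\mathcal P_\Lambda$,
\[
\|\Op_\rho(b)f\|_1\leq C\Lambda\rho+C\rho^{3/4}\,\omega(f,\rho).
\]
\end{lem}

\begin{proof}
Fix $s>0$ so small that $e^{is\tau}\neq1$ on the support of $b$, and write $b=(e^{is\tau}-1)\,c$. Then $\check b(z,h)=\check c(z,h-sX(z))-\check c(z,h)$. Since $X\in C^{3/4}$,
\[
\ell_z(\phi_{-s\rho}y)=\ell_z(y)-s\rho X(z)+O\big(\rho\,(\rho+|y-z|)^{3/4}\big).
\]
Hence $k_b(z,y)=k_c(z,\phi_{-s\rho}y)-k_c(z,y)+O(\rho^{3/4})\,w_\rho$. By the invariance of $\mu$, the first two terms contribute
\[
\int k_c(z,y)\,\big(f(\phi_{s\rho}y)-f(y)\big)\,d\mu(y),
\]
whose $L^1$ norm is at most $C\Lambda\rho$.
\end{proof}

\subsection{A first bound on the Pinsker algebra}

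Choose smooth even functions $\chi^\pm$ on $T^*N\setminus0$, homogeneous of degree $0$ and supported in $\mathcal W^\pm$, with
\[
\chi^\pm=1\quad\mbox{on}\quad\{\pm q\geq0,\ |\tau|\leq|\zeta^\perp|\}.
\]
Choose $\beta\in C_c^\infty((1/2,2))$ with $\sum_{j\in\mathbb Z}\beta(2^{-j}s)=1$ for $s>0$. Put
\[
b^\pm=\chi^\pm\,\beta(|\zeta|),\qquad\Delta^\pm_\rho=\Op_\rho(b^\pm),\qquad C_0=\max_\pm\|b^\pm\|_* ,
\]
and fix an integer $j_0\geq0$ such that
\begin{equation}\label{j0}
C_0\sum_{j\geq j_0}2^{-j/2}\leq\frac12 .
\end{equation}

Let $b$ be any symbol supported in $\mathcal W^\pm$. On its support, $|\zeta^\perp|$ is bounded below and $\tau$ is bounded. Let $L$ be a large integer. By Lemma~\ref{lem:cone} and the inequality $|\zeta^\perp|^2\geq2|q|$, the image of this support at time $\pm L$ lies in $\{\chi^\pm=1,\ 2^{j_0}\leq|\zeta|\leq2^{j_1}\}$ for some $j_1$. So Lemma~\ref{lem:tr} applies with $p=\sum_{j=j_0}^{j_1}b^\pm(z,2^{-j}\zeta)$, and gives
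\begin{equation}\label{LY}
\|\Op_\rho(b)(f\circ\phi_{\pm L})\|_1\leq\|b\|_*\sum_{j=j_0}^{j_1}\|\Delta^\pm_{2^{-j}\rho}f\|_1+\eps(\rho)\,\rho^{1/2}\,\omega(f,\rho).
\end{equation}

\begin{lem}\label{lem:pinsker}
There is $C$ such that $\|\Delta^\pm_\rho f\|_1\leq C\rho^{1/2}$ for every $\Pi$-measurable $f$ with $|f|\leq1$.
\end{lem}

\begin{proof}
We treat the sign $+$; for the other one, replace $\phi_L$ by $\phi_{-L}$. Fix $L$ so that \eqref{LY} holds for $b=b^+$, and put $[f]=\sup_\rho\rho^{-1/2}\|\Delta^+_\rho f\|_1$. By \eqref{j0}, there is $C_1$ such that
\begin{equation}\label{contr}
[f\circ\phi_L]\leq\tfrac12[f]+C_1\qquad\mbox{whenever }|f|\leq1.
\end{equation}
Note also that $[\,\cdot\,]$ is lower semicontinuous on $L^1$.

Let $\mathcal A$ be a finite partition with piecewise smooth boundaries. Let $\mathcal F_l$ be the set of functions bounded by $1$ which are measurable with respect to $\bigvee_{0\leq i<l}\phi_{-iL}\mathcal A$. Define
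\[
\Theta^l_\rho(z)=\sup_{f\in\mathcal F_l}|\Delta^+_\rho f(z)|,\qquad\theta_l=\sup_\rho\rho^{-1/2}\|\Theta^l_\rho\|_1 .
\]
The functions $\Theta^l_\rho$ are uniformly bounded, and $\theta_0=0$ because $\mathcal F_0$ consists of constants.

Let $f\in\mathcal F_{l+1}$, and let $\mathcal A(z)$ be the atom containing $z$. On this atom, $f=f'\circ\phi_L$ for some $f'\in\mathcal F_l$. Hence
\[
|\Delta^+_\rho f(z)|\leq|\Delta^+_\rho(f'\circ\phi_L)(z)|+C\int_{y\notin\mathcal A(z)}w_\rho(z,y)\,d\mu(y).
\]
The last term has $L^1$ norm at most $C_{\mathcal A}\,\rho$. We bound the first one by \eqref{point}, whose kernels do not depend on $f'$. Taking the supremum over $f$ and then integrating gives
\[
\|\Theta^{l+1}_\rho\|_1\leq C_0\sum_{j=j_0}^{j_1}\|\Theta^l_{2^{-j}\rho}\|_1+C_{\mathcal A}\,\rho^{1/2}.
\]
So $\theta_{l+1}\leq\theta_l/2+C_{\mathcal A}$, and $\theta_l\leq2C_{\mathcal A}$ for all $l$. By martingale convergence, $[f]\leq2C_{\mathcal A}$ whenever $|f|\leq1$ and $f$ is measurable with respect to $\bigvee_{i\geq0}\phi_{-iL}\mathcal A$.

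If $f$ is measurable with respect to the tail \eqref{tail}, this bound applies to $f\circ\phi_{-kL}$ for every $k$. Using \eqref{contr} $k$ times and letting $k\to\infty$, we obtain $[f]\leq2C_1$. This constant no longer depends on $\mathcal A$. Since the tails increase to $\Pi$, martingale convergence completes the proof.
\end{proof}

\subsection{Proof of (i)}

From now on the constants may depend on $\Lambda$. Put
\[
S(\rho)=\sup_{f\in\mathcal P_\Lambda}\max_\pm\|\Delta^\pm_\rho f\|_1,\qquad\Omega(\rho)=\sup_{f\in\mathcal P_\Lambda}\omega(f,\rho).
\]
Lemma~\ref{lem:pinsker} says that $S(\rho)\leq C\rho^{1/2}$. Since $\mathcal P_\Lambda$ is invariant under the flow, \eqref{LY} gives
\begin{equation}\label{S}
S(\rho)\leq C_0\sum_{j\geq j_0}S(2^{-j}\rho)+\eps(\rho)\,\rho^{1/2}\,\Omega(\rho).
\end{equation}
A symbol $b$ supported in $\{\zeta^\perp\neq0\}$ is the sum of two symbols supported in $\mathcal W^+$ and $\mathcal W^-$. So \eqref{LY} also gives, for $f\in\mathcal P_\Lambda$,
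\begin{equation}\label{gen}
\|\Op_\rho(b)f\|_1\leq C\sum_{j\geq0}S(2^{-j}\rho)+\eps(\rho)\,\rho^{1/2}\,\Omega(\rho).
\end{equation}
By Lemma~\ref{lem:neutral}, the same bound holds for an arbitrary symbol, with an additional term $C\rho$.

We now pass to the ordinary Fourier transform. Cover $N$ by finitely many charts which trivialize the fibration $\pi$. Choose smooth cutoffs $\psi$, supported in these charts and equal to $1$ on open sets which still cover $N$. For $f\in\mathcal P_\Lambda$, view $F=\psi f$ as a function on $\RR^m$.

Let $\gamma\in C_c^\infty(\RR^m\setminus\{0\})$ be even. A comparison of kernels shows that $\gamma(\rho D)F=\Op_\rho(\psi\gamma)f+O(\rho)$ in $L^2$. As $\Op_\rho(\psi\gamma)f$ is uniformly bounded,
\begin{equation}\label{four}
\int|\gamma(\rho\zeta)|^2\,|\hat F(\zeta)|^2\,d\zeta\leq C\|\Op_\rho(\psi\gamma)f\|_1+C\rho^2 .
\end{equation}
In addition, since $(1+|h|)^{-m-3}$ has a finite second moment, Plancherel's theorem gives
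\begin{equation}\label{planch}
\omega(f,\rho)^2\leq C\rho^2+C\sum_\psi\int\min(1,\rho^2|\zeta|^2)\,|\hat F(\zeta)|^2\,d\zeta .
\end{equation}

Assume that $\Omega(\rho)^2\leq K\rho^s$ for all $\rho$, with some $s\in[0,1]$. This is true for $s=0$. Put $s'=(1+s)/2$. By \eqref{j0}, the sum in \eqref{S} multiplies any power $\rho^r$ with $r\geq1/2$ by at most $1/2$. Iterating \eqref{S} $k$ times gives
\[
S(\rho)\leq2^{-k}C\rho^{1/2}+C\sqrt K\,\rho^{s'} .
\]
Letting $k\to\infty$ removes the first term. Then \eqref{gen}, with its additional term, and \eqref{four} yield
\begin{equation}\label{shell}
S(\rho)+\int_{1\leq\rho|\zeta|\leq2}|\hat F|^2\,d\zeta\leq C(1+\sqrt K)\,\rho^{s'} .
\end{equation}
Summing over dyadic shells in \eqref{planch}, we get $\Omega(\rho)^2\leq C(1+\sqrt K)\,\rho^{s'}$. The constant does not depend on $s$, because $s'\in[1/2,1]$.

We repeat this argument. The exponents tend to $1$, while the iterates of $K\mapsto C(1+\sqrt K)$ stay bounded. Hence $\Omega(\rho)^2\leq C\rho$, which is (i). Moreover \eqref{shell} now holds with $s'=1$.

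\subsection{Proof of (ii)}

So far we have only used that $\eps(\rho)$ is bounded. We now use that it tends to $0$. The number $\limsup_{\rho\to0}S(\rho)/\rho$ is finite by \eqref{shell}. By \eqref{S}, \eqref{j0} and (i), it is at most half of itself. Hence $S(\rho)=o(\rho)$, and \eqref{gen} gives
\begin{equation}\label{small}
\|\Op_\rho(b)f\|_1=o(\rho)
\end{equation}
for $f\in\mathcal P_\Lambda$ and every symbol $b$ supported in $\{\zeta^\perp\neq0\}$.

In one of our charts, let $e$ be a coordinate vector tangent to the fibers of $\pi$. If $\zeta\cdot e\neq0$, then $\eta\neq0$, so $\zeta^\perp\neq0$. Fix $\sigma\in(0,1)$ and split the integral
\[
\|F(\cdot+\rho e)-F\|_{L^2}^2=(2\pi)^{-m}\int|e^{i\rho\,\zeta\cdot e}-1|^2\,|\hat F(\zeta)|^2\,d\zeta
\]
into two parts.

On the cone $|\zeta\cdot e|\geq\sigma|\zeta|$, the mass of $|\hat F|^2$ in the shell $2^k\leq|\zeta|\leq2^{k+1}$ is $o(2^{-k})$, by \eqref{four} and \eqref{small}. This cone therefore contributes
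\[
O(\rho^2)+\sum_{k\geq0}\min(1,4^k\rho^2)\,o(2^{-k})=o(\rho).
\]
On the complement, $|e^{i\rho\zeta\cdot e}-1|^2\leq4\min(1,\sigma^2\rho^2|\zeta|^2)$. By \eqref{shell} with $s'=1$, its contribution is at most $C\sigma\rho$, with $C$ independent of $\sigma$. Since $\sigma$ is arbitrary,
\[
\|F(\cdot+\rho e)-F\|_{L^2}^2=o(\rho).
\]

Finally, let $f$ be an indicator function. Then $|f(z+\rho e)-f(z)|^2=|f(z+\rho e)-f(z)|$. On the open set where $\psi=1$, the difference quotients $\rho^{-1}(f(\cdot+\rho e)-f)$ thus tend to $0$ in $L^1_{loc}$, and $\partial_ef=0$ in the sense of distributions. This holds for every vertical direction $e$ in every chart. The fibers of $\pi$ are connected, so $f$ is a function of $x$ alone. This proves (ii), and completes the proof of Prop.~\ref{prop:osc}.

\end{document}
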